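\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}

\begin{document}

\title[Global solutions to the thin obstacle problem]{Classification of global solutions to the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the solutions of polynomial growth of the thin obstacle (Signorini) problem in a half-space of $\R^{n+1}$, with no assumption on the contact set. An explicit spectral map identifies the solutions of growth order at most $k$ (for odd $k$) or less than $k$ (for even $k$) with a Euclidean space of dimension $\binom{n+k-1}{n}$. At quadratic growth we show that every nontrivial contact set is a half-space, an ellipsoid, a paraboloid, or a cylinder over one of the latter two. This is the thin counterpart of the theorem of Eberle--Figalli--Weiss. We also obtain homogeneous solutions of non-integer degree in $\R^3$ whose contact sets are not half-planes. The proof adapts the spectral parametrization used by Choi--Du--Zhao for ancient ovals. Its new ingredient is a weighted identity which gives spectral uniqueness without any smallness condition.
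\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Global solutions of a free boundary problem are the limits that appear when a solution is rescaled about moving centers. Like ancient solutions of geometric flows, they model the regions near a singularity, and one wants to know all of them.

For the classical obstacle problem this has been achieved. Compact contact sets with interior are ellipsoids \cite{Dive,DF,FS}, and Eberle, Figalli and Weiss \cite{EFW} proved that the unbounded ones are half-spaces, paraboloids, and cylinders over ellipsoids or paraboloids.

This paper concerns the thin obstacle problem. Let $n\ge1$ and let $H=\{X=(x,y)\in\R^n\times\R: y>0\}$. A \emph{global solution} is a function $u\in C^1(\overline H)$ with
\begin{equation}\label{signorini}
\Delta u=0\ \text{ in }H,\qquad u\ge0,\quad u_y\le0,\quad u\,u_y=0\ \text{ on }\partial H.
\end{equation}
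Its contact set is $K(u)=\{x:u(x,0)=0\}$. Its \emph{growth order} $\kappa(u)$ is the infimum of the $\gamma\ge0$ for which $|u|\le C(1+|X|)^\gamma$.

Let us recall what is known. The case $\kappa(u)<2$ follows from the work of Athanasopoulos, Caffarelli and Salsa \cite{ACS}. Eberle, Ros-Oton and Weiss \cite{ERW} characterized the solutions of polynomial growth with \emph{compact contact set} by their asymptotic polynomials. Eberle and Yu \cite{EY} showed that at quadratic growth these sets are ellipsoids. At the other extreme, Fern\'andez-Real and Yu \cite{FY} classified the solutions with \emph{bounded positivity set} $\R^n\setminus K(u)$, and Kitano \cite{Kitano} recently proved that at cubic growth these sets are ellipsoids too.

In the last four works the free boundary is bounded, so the problem is linear near infinity. Our aim is to remove this restriction. One obstacle is that the possible blowdowns are not known. Homogeneous solutions of integer degree are polynomials \cite{GP,FRS}, but for other degrees there is no list, even in $\R^3$; see \cite{SY}. Our classification does not need such a list.

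\subsection{Main results}
For an integer $k\ge1$ define
\[
\cS_k=\begin{cases}\{u\text{ global solution}:\kappa(u)\le k\}&\text{if $k$ is odd},\\
\{u\text{ global solution}:\kappa(u)< k\}&\text{if $k$ is even}.\end{cases}
\]
The classes $\cS_1\subset\cS_2\subset\cdots$ exhaust the solutions of polynomial growth.

Let $\cP_{k}$ be the space of polynomials on $\R^n$ of degree at most $k$. For a polynomial $q$, let $\hat q$ be the harmonic polynomial with $\hat q=\hat q_y=q$ on $\partial H$. Put $e=(0,1)$ and $T=y^{-1}\partial_y$. For harmonic functions $v,w$ in $H$ set
\begin{equation}\label{defJ}
J(v,w)=\sum_{j=0}^k\frac{1}{(k-j)!}\Big((-T)^j\big\langle D^{k-j}v,D^{k-j}w\big\rangle\Big)(e),
\end{equation}
where $D^lw$ is the full tensor of $l$-th derivatives in $\R^{n+1}$. The \emph{spectral map} $\cE=\cE_k$ takes values in the dual space $\cP_{k-1}^*$ and is given by
\begin{equation}\label{defE}
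\cE(w)(q)=-2J(w,\hat q),\qquad q\in\cP_{k-1}.
\end{equation}
It depends only on the $k$-jet of $w$ at $e$. For solutions with $\kappa(u)<k$ it is a moment map (see Remark \ref{rem-moments}):
\begin{equation}\label{moments}
\cE(u)(q)=c_{n,k}\int_{\R^n}\frac{(u+u_y)(x,0)\,q(x)}{(1+|x|^2)^{k+(n-1)/2}}\,dx .
\end{equation}

\begin{theorem}[classification of global solutions]\label{main}
For all $n,k\ge1$ the map $\cE:\cS_k\to\cP_{k-1}^*$ is a bijection. For every $R\ge2$ there is $C=C(n,k,R)$ such that
\[
C^{-1}|\cE(u)-\cE(v)|\le\sup_{B_R\cap H}|u-v|\le C|\cE(u)-\cE(v)|\qquad\text{for all }u,v\in\cS_k .
\]
In particular $\cS_k$, with the topology of locally uniform convergence, is homeomorphic to $\R^d$, where $d=\binom{n+k-1}{n}$.
\end{theorem}

The map $\cE$ commutes with positive multiples and with $O(n)$. Hence the moduli space of nonzero elements of $\cS_k$, modulo these operations, is $S^{d-1}/O(n)$.

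At quadratic growth the solutions can be written down.

\begin{theorem}[classification at quadratic growth]\label{quadrics}
Let $u$ be a global solution with $|u|\le C(1+|X|^2)$. After a rigid motion of $\R^n$, one of the following holds.
\begin{enumerate}
\item[(i)] $u$ is a harmonic polynomial, even in $y$.
\item[(ii)] $u=-cy$ with $c>0$.
\item[(iii)] $u=c\operatorname{Re}(x_1+iy)^{3/2}$ with $c>0$.
\item[(iv)] There are $m\ge1$ and $b_1,\dots,b_m>0$ such that
\[
K(u)=\Big\{\sum_{i\le m}\frac{x_i^2}{b_i}\le1\Big\}\qquad\text{or}\qquad K(u)=\Big\{\sum_{i\le m}\frac{x_i^2}{b_i}\le x_{m+1}\Big\}.
\]
\end{enumerate}
Every set in \textup{(iv)} occurs, and it determines $u$ up to a positive factor.
\end{theorem}

Comparing consecutive classes $\cS_k$ produces homogeneous solutions.

\begin{corollary}[homogeneous solutions with prescribed symmetry]\label{cones}
Suppose that a subgroup $G\subset O(n)$ fixes a nonzero homogeneous polynomial of odd degree $j$. Then there is a nonzero $G$-invariant homogeneous solution with degree in $(j,j+1)$. In particular, for $n=2$ and every odd $j\ge3$ there is one that is invariant under rotation by $2\pi/j$.
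\end{corollary}

The earlier examples of non-integer degree that we know of have a half-space as contact set, cf.\ \cite{SY}. We do not determine the exact degrees in Corollary \ref{cones}.

Our strategy comes from the classification of ancient ovals in mean curvature flow by Choi, Du and Zhao \cite{CDZhao}, which builds on \cite{CDZhu,CHH}. They record finitely many spectral coefficients of a solution at one fixed scale. A spectral uniqueness theorem shows that these coefficients determine the solution. A degree argument for approximating solutions shows that they can be prescribed, and scaling is kept as a free parameter during this argument. We follow the same scheme. Working at a fixed scale is what allows us to ignore the unknown asymptotics at infinity.

The main difficulty is spectral uniqueness. For ovals it is proved for flows close to a cylinder, whereas two solutions of \eqref{signorini} need not be close to any common model. The only information on their difference $w$ along $\partial H$ is $ww_y\ge0$. We show that this suffices, by means of the identity
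\[
J(w,w)+\int_H\Gamma\,|D^{k+1}w|^2+\int_{\partial H}\varrho\,ww_y=\text{a term at infinity},
\]
where $\Gamma$ and $\varrho$ are explicit positive weights. The form $J$ turns out to have exactly $\dim\cP_{k-1}$ negative directions, and the term at infinity is nonpositive for differences of elements of $\cS_k$.

\begin{remark}
The resulting inequality plays the role of the cone condition for inertial manifolds \cite{MS}. It is related in spirit to weighted positivity of the fractional Laplacian \cite{Eilertsen}. The weight $\Gamma$ is built from Weinstein's recursions for axially symmetric potentials \cite{Weinstein}. Formula \eqref{defv} below is a flattened form of the classical expression for the potential of an ellipsoid in confocal coordinates. The compact case of Theorem \ref{quadrics} is due to \cite{EY}.
\end{remark}

\section{Preliminaries}

We write $B_R^+=B_R\cap H$ and $t_\pm=\max(\pm t,0)$, and we identify $\partial H$ with $\R^n$. Constants may depend on $n$ and $k$.

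For a polynomial $q$ on $\R^n$, let $q^\ev$ and $q^\od$ be the harmonic polynomials whose Cauchy data $(P,P_y)$ on $\partial H$ are $(q,0)$ and $(0,q)$. They are even and odd in $y$ respectively, and $\hat q=q^\ev+q^\od$. Every harmonic polynomial of degree at most $k$ is uniquely $f^\ev+g^\od$ with $f\in\cP_k$ and $g\in\cP_{k-1}$.

We use two standard results; see also \cite[Chapter 9]{PSU}.

\begin{theorem}[regularity \cite{AC}]\label{regularity}
Each of the following is equivalent to $u$ being a global solution.
\begin{enumerate}
\item[(a)] $u\in H^1_{\mathrm{loc}}(\overline H)$ has nonnegative trace, and $\int_H\nabla u\cdot\nabla(\eta(v-u))\ge0$ for all $0\le\eta\in C_c^\infty(\R^{n+1})$ and all $v\in H^1_{\mathrm{loc}}(\overline H)$ with nonnegative trace.
\item[(b)] The even extension of $u$ is continuous, superharmonic, nonnegative on $\partial H$, and harmonic outside $K(u)\times\{0\}$.
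\end{enumerate}
Solutions satisfy $\|u\|_{C^{1,1/2}(B_1^+)}\le C\|u\|_{L^2(B_2^+)}$.
\end{theorem}

\begin{theorem}[frequency \cite{ACS}]\label{frequency}
Let $u\not\equiv0$ be a global solution. The frequency $N(r)=r\int_{B_r^+}|\nabla u|^2\big/\int_{\partial B_r\cap H}u^2$ is nondecreasing, with limit $\kappa(u)$, and it is constant only if $u$ is homogeneous.

If $\kappa=\kappa(u)<\infty$, then $|u|\le C(1+|X|)^\kappa$. Moreover, as $R\to\infty$ the functions $u(R\,\cdot)/\|u(R\,\cdot)\|_{L^2(B_1^+)}$ subconverge in $C^1_{\mathrm{loc}}(\overline H)$ to nonzero $\kappa$-homogeneous solutions, called blowdowns.

If $0\in\partial K(u)$, then $N(0+)\ge3/2$. The homogeneous solutions with degree in $(1,2)$ are the rotations of $c\operatorname{Re}(x_1+iy)^{3/2}$, $c\ge0$.
\end{theorem}

\begin{proposition}[integer blowdowns, cf.\ \cite{GP,FRS}]\label{integer}
If $\kappa(u)\le k$, then the functions $R^{-k}u(R\,\cdot)$, $R\ge1$, are precompact in $C^1_{\mathrm{loc}}(\overline H)$. Every limit $U$ as $R\to\infty$ is a $k$-homogeneous harmonic polynomial, possibly zero. It is odd in $y$ if $k$ is odd, and even in $y$ if $k$ is even.
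\end{proposition}

\begin{proof}
Precompactness and homogeneity follow from the two theorems above. For any $k$-homogeneous harmonic polynomial $P$, Green's formula on $B_1^+$ gives $\int_{\{|x|<1\}}(UP_y-PU_y)(x,0)\,dx=0$. For odd $k$, the choice $P=(|x|^{k-1})^\od$ shows that $U=0$ on $\partial H$. For even $k$, the choice $P=(|x|^k)^\ev$ shows that $U_y=0$ on $\partial H$. In both cases $U$ reflects to an entire homogeneous harmonic function.
\end{proof}

\section{Weighted identity and spectral uniqueness}

Fix $k\ge1$ and $\omega_0\in S^{2k}$, and define
\[
\Phi(x,y)=c\int_{S^{2k}}\big(|x|^2+|y\omega_0-\omega|^2\big)^{-\frac{n+2k-1}{2}}\,d\omega .
\]
This is the Newtonian potential of the sphere $\{0\}\times S^{2k}\subset\R^n\times\R^{2k+1}$, written in the radial variable $y$. It is positive, locally integrable, even in $y$, and smooth away from $\pm e$. We choose $c>0$ so that
\begin{equation}\label{Phi}
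(\Delta+2kT)\Phi=-\delta_e\quad\text{in }H .
\end{equation}
Set $F=y^{2k}\Phi$ and
\[
\Gamma=\frac{2F}{k!},\qquad \varrho(x)=\frac{2\,(2k)!}{2^kk!}\,\Phi(x,0)=c_{n,k}(1+|x|^2)^{-k-\frac{n-1}2}.
\]
The definition of $\Phi$ gives
\begin{equation}\label{lowerGamma}
\Gamma\ge C^{-1}y^{2k}(1+|X|)^{1-n-2k}.
\end{equation}
For $w$ harmonic in $H$ let
\[
\cW(w)=J(w,w)+\int_H\Gamma\,|D^{k+1}w|^2\in(-\infty,\infty].
\]
By Fatou's lemma, $\cW$ is lower semicontinuous under locally uniform convergence in $H$. We write $P^*(x,y)=P(x,-y)$.

\begin{proposition}[weighted identity]\label{identity}
Let $w\in C^1(\overline H)$ be harmonic in $H$, and assume that $\varrho ww_y$ is nonnegative or integrable on $\partial H$. Suppose that for some $R_i\to\infty$ the functions $w_i=R_i^{-k}w(R_i\,\cdot)$ are bounded in $C^1(B_3^+)$ and converge uniformly there to a $k$-homogeneous harmonic polynomial $P$, possibly zero. Then
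\begin{equation}\label{eq-identity}
\cW(w)+\int_{\partial H}\varrho\,ww_y=\frac1{k!}\big\langle D^kP,D^kP^*\big\rangle .
\end{equation}
\end{proposition}

\begin{proof}
We first compute $\Delta^{k+1}$ of $F1_H$.

\begin{claim}[polyharmonic weight]\label{poly}
For every $h\in C_c^\infty(\R^{n+1})$,
\[
\int_HF\Delta^{k+1}h+\sum_{j=0}^k\frac{2^jk!}{(k-j)!}\big((-T)^j\Delta^{k-j}h\big)(e)+(2k)!\int_{\partial H}\Phi\,h_y=0 .
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{poly}]
Put $L_l=\Delta-2(l-1)T$. For any distribution $W$ in $H$, direct differentiation gives
\[
TL_lW=L_{l-1}TW,\qquad \Delta(yW)=yL_lW+2l\,yTW .
\]
The function $V=y^{2k-1}\Phi$ satisfies $L_kV=y^{2k-1}(\Delta+2kT)\Phi=-\delta_e$ by \eqref{Phi}. Hence $L_{k-j}T^jV=-T^j\delta_e$, and the distributions $F_j=yT^jV$ satisfy
\[
\Delta F_j=-yT^j\delta_e+2(k-j)F_{j+1}.
\]
Since $F_0=F$, iteration yields
\[
\Delta^{k+1}F=-\sum_{j=0}^k\frac{2^jk!}{(k-j)!}\,\Delta^{k-j}\big(yT^j\delta_e\big)\quad\text{in }H .
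\]
The formal adjoint of $T$ maps $y\varphi$ to $-yT\varphi$. Therefore $yT^j\delta_e$ acts on a test function $\varphi$ as $((-T)^j\varphi)(e)$.

Near $\partial H$ the function $F$ is smooth, even in $y$, and vanishes to order $2k$. Thus $\Delta^k(F1_H)=(\Delta^kF)1_H$ there. The function $\Delta^kF$ is harmonic and even near $\partial H$, with trace $(2k)!\,\Phi(x,0)$. So $\Delta^{k+1}(F1_H)=(2k)!\,\Phi(x,0)\,\delta'(y)$ near $\partial H$. The claim follows.
\end{proof}

Let $\chi$ be a smooth, radial, radially nonincreasing cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Put $\chi_R=\chi(\cdot/R)$ for $R\ge2$. We apply Claim \ref{poly} to a function equal to $\chi_R\,w(\cdot+\varepsilon e)^2$ on $\overline H$. Note that $\Delta^l(w^2)=2^l|D^lw|^2$ and that $\partial_y\chi_R=0$ on $\partial H$.

On bounded sets, interior estimates give $|D^lw|\le Cy^{1-l}$ for $l\ge1$. Hence $|D^{k+1}w|^2$ and all derivatives of $w^2$ of order at most $2k+1$ are $O(y^{-2k})$. Dominated convergence therefore allows $\varepsilon\to0$. After dividing by $2^kk!$ we obtain
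\begin{equation}\label{cutoff}
J(w,w)+\int_H\chi_R\Gamma|D^{k+1}w|^2+\int_{\partial H}\chi_R\,\varrho\,ww_y=E_R(w),
\end{equation}
where
\[
E_R(w)=-\frac1{2^kk!}\int_HF\,\big[\Delta^{k+1}(\chi_Rw^2)-\chi_R\Delta^{k+1}(w^2)\big].
\]
A change of variables gives
\[
E_{R_i}(w)=-\frac1{2^kk!}\int_{B_2^+\setminus B_1^+}R_i^{n-1}F(R_iX)\,\big[\Delta^{k+1}(\chi w_i^2)-\chi\Delta^{k+1}(w_i^2)\big]\,dX .
\]
On this region $R_i^{n-1}F(R_iX)$ is at most $Cy^{2k}$ and converges to a fixed multiple of $y^{2k}|X|^{1-n-2k}$. The bracket contains at most $2k+1$ derivatives of $w_i^2$, so it is bounded by $Cy^{-2k}$ uniformly in $i$. Thus $E_{R_i}(w)$ converges to a number $E(P)$ that depends only on $P$.

To identify $E(P)$, take $w=P$ in \eqref{cutoff}. The bulk term vanishes. So does the boundary term, because $(PP_y)(x,0)$ is an odd function of $x$. Hence $E(P)=J(P,P)$. Now $D^{k-j}P(0,y)=y^j\partial_y^jD^{k-j}P/j!$ and $T^jy^{2j}=2^jj!$, so
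\[
J(P,P)=\frac1{k!}\sum_{j=0}^k\binom kj(-2)^j|\partial_y^jD^{k-j}P|^2
=\frac1{k!}\big\langle D^kP,(I-2e\otimes e)^{\otimes k}D^kP\big\rangle .
\]
This is the right-hand side of \eqref{eq-identity}. Finally we let $R=R_i\to\infty$ on the left of \eqref{cutoff}, using monotone or dominated convergence.
\end{proof}

Applied to polynomials, the identity determines the signature of $J$.

\begin{proposition}[signature]\label{signature}
The form $J$ is positive definite on the space of harmonic polynomials $P$ of degree at most $k$ with $\cE(P)=0$. Moreover,
\begin{equation}\label{Eeven}
\cE(f^\ev)(q)=\int_{\R^n}\varrho fq\qquad\text{for all }f,q\in\cP_{k-1}.
\end{equation}
\end{proposition}

\begin{proof}
Proposition \ref{identity} (weighted identity) gives
\begin{align}
J(f^\ev,f^\ev)&=\tfrac1{k!}|D^kf^\ev|^2&&(f\in\cP_k),\label{Jeven}\\
J(f^\ev+g^\od,f^\ev+g^\od)&=-\int\varrho fg-\tfrac1{k!}|D^kg^\od|^2&&(f,g\in\cP_{k-1}).\label{Jmixed}
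\end{align}
The integral converges since $\varrho fg=O(|x|^{-n-1})$. Polarizing \eqref{Jmixed} gives \eqref{Eeven}. Taking $f=g=q$ shows that $J(\hat q,\hat q)<0$ for $q\ne0$.

Suppose $\cE(P)=0$, and write $P=\hat q+f^\ev$ with $q\in\cP_{k-1}$ and $f\in\cP_k$. Since $J(P,\hat q)=0$, formula \eqref{Jeven} gives
\[
J(P,P)=\tfrac1{k!}|D^kf^\ev|^2-J(\hat q,\hat q)\ge0 .
\]
Equality forces $q=0$ and $f\in\cP_{k-1}$. Then $0=\cE(P)(f)=\int\varrho f^2$, so $P=0$.
\end{proof}

\begin{remark}\label{rem-moments}
If $u$ is a solution with $\kappa(u)<k$ and $q\in\cP_{k-1}$, then $\varrho(u+u_y)q$ is integrable on $\partial H$. Subtracting the identities \eqref{eq-identity} for $u$ and for $\hat q$ from the one for $u+\hat q$ gives \eqref{moments}.
\end{remark}

\begin{proposition}[coercivity]\label{coercive}
There are constants $C_0$ and $C_R$ such that every harmonic function $w$ in $H$ satisfies, for all $R\ge2$,
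\[
\|w\|_{H^1(B_R^+)}^2\le C_R\big(\cW(w)+C_0|\cE(w)|^2\big).
\]
\end{proposition}

\begin{proof}
Both $J(w,w)$ and $\cE(w)$ depend only on the Taylor polynomial of $w$ of degree $k$ at $e$, which is harmonic. By Proposition \ref{signature} (signature), $J+C_0|\cE|^2$ is positive definite on such polynomials if $C_0$ is large. So it suffices to bound $\|w\|^2_{H^1(B_R^+)}$ by a multiple of
\[
M=\sum_{l\le k}|D^lw(e)|^2+\int_H\Gamma|D^{k+1}w|^2 .
\]
By \eqref{lowerGamma} and the mean value property, $|D^{k+1}w|^2\le CM$ on each compact subset of $H$. Taylor's formula gives the same bound for $w$ and its lower derivatives. Next we use Hardy's inequality
\[
\int_0^Ry^{2j-2}\varphi^2\,dy\le C\int_0^Ry^{2j}(\varphi')^2\,dy+CR^{2j-1}\varphi(R)^2,
\]
valid for $j\ge1$ and $\varphi\in C^1((0,R])$. Apply it to the components of $D^jw(x,\cdot)$ for $j=k,\dots,1$, and integrate over $|x|<R$. Together with \eqref{lowerGamma}, this bounds the integral of $|\nabla w|^2$ over $\{|x|<R,\ 0<y<R\}$ by $C_RM$. One more application, with $j=1$ and $\varphi=w(x,\cdot)$, bounds the integral of $w^2$.
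\end{proof}

\begin{theorem}[spectral uniqueness]\label{uniqueness}
Let $u,v$ be global solutions with growth order at most $k$. Assume that either $u,v\in\cS_k$, or $R_i^{-k}(u-v)(R_i\,\cdot)\to0$ locally uniformly for some $R_i\to\infty$. Then, for all $R\ge2$,
\[
\sup_{B_R^+}|u-v|\le C_R|\cE(u)-\cE(v)| .
\]
\end{theorem}

\begin{proof}
The difference $w=u-v$ satisfies $ww_y=-uv_y-vu_y\ge0$ on $\partial H$. By Proposition \ref{integer} (integer blowdowns), the hypotheses of Proposition \ref{identity} hold along a subsequence. The limit $P$ is zero in the second case, and also in the first case if $k$ is even. In the remaining case $P$ is odd in $y$. So the right-hand side of \eqref{eq-identity} is nonpositive, and $\cW(w)\le0$.

Proposition \ref{coercive} (coercivity) now gives $\|w\|_{L^2(B_{2R}^+)}\le C_R|\cE(w)|$. Since $ww_y\ge0$ on $\partial H$, the even extension of $w^2$ is subharmonic, and the pointwise bound follows.
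\end{proof}

\section{Existence with prescribed spectral value}

We construct solutions as limits of solutions to penalized problems. The following criterion keeps the limit in the right class.

\begin{proposition}[growth criterion]\label{criterion}
If a global solution $u$ satisfies $\cW(u(R\,\cdot))\le0$ for all $R\ge1$, then $u\in\cS_k$.
\end{proposition}

\begin{proof}
Assume $u\not\equiv0$. By Proposition \ref{coercive} (coercivity) and interior estimates,
\[
\|u(R\,\cdot)\|_{L^2(B_4^+)}\le C|\cE(u(R\,\cdot))|\le C\|u(R\,\cdot)\|_{L^2(B_2^+)}\qquad(R\ge1).
\]
This doubling inequality gives $\kappa=\kappa(u)<\infty$. Let $U$ be a blowdown. Lower semicontinuity gives $\cW(U)\le0$.

If $\kappa<k$ we are done, so suppose $\kappa\ge k$. Then $\int_1^\infty r^{2(\kappa-k)-1}dr=\infty$. By \eqref{lowerGamma} and homogeneity, the finiteness of $\cW(U)$ forces $D^{k+1}U=0$. So $U$ is a polynomial and $\kappa=k$.

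The polynomials $U(\cdot,0)$ and $U_y(\cdot,0)$ have product zero, so $U$ is even or odd in $y$. The even case contradicts \eqref{Jeven}, since $J(U,U)\le0$. Hence $U_y(\cdot,0)$ is a nonzero, nonpositive, homogeneous polynomial of degree $k-1$. Thus $k$ is odd, and $u\in\cS_k$.
\end{proof}

\begin{theorem}[existence with prescribed spectral value]\label{existence}
For every $\mu\in\cP_{k-1}^*$ there is $u\in\cS_k$ with $\cE(u)=\mu$.
\end{theorem}

\begin{proof}
\textbf{Degree argument.} Fix $0\le\theta\in C_c^\infty(\R^n)$ and a ball $\Omega\subset\R^n$ containing its support. For $\sigma\in L^2(\Omega)$ let $S\sigma$ be the single layer potential in $H$, normalized by $-\partial_yS\sigma=\sigma$ on $\partial H$. By \eqref{Eeven} there is a unique $f\in\cP_{k-1}$ such that
\[
u[\sigma]=S\sigma+f^\ev\qquad\text{satisfies}\qquad\cE(u[\sigma])=\mu .
\]
The polynomial $f$ is a continuous affine function of $\sigma$, and the kernel of $S$ is weakly singular on $\partial H$. Therefore $\mathcal K(\sigma)=\theta\,(u[\sigma](\cdot,0))_-$ is a continuous compact map of $L^2(\Omega)$ into itself.

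Suppose $\sigma=t\mathcal K(\sigma)$ with $t\in[0,1]$, and let $u=u[\sigma]$. Iterating the smoothing property of $S$ shows that $\sigma$ is bounded, and then H\"older continuous with compact support. So $u\in C^1(\overline H)$, the gradient of $S\sigma$ is bounded, and $S\sigma$ grows at most logarithmically. On $\partial H$ we have $uu_y=t\theta u_-^2\ge0$. Proposition \ref{identity} (weighted identity) applies with $P=0$ to $u$ and to each $u(R\,\cdot)$. It gives
\begin{equation}\label{penalized}
\cW(u)+\int_{\partial H}\varrho\,t\theta u_-^2=0,\qquad \cW(u(R\,\cdot))\le0\quad(R\ge1).
\end{equation}
Proposition \ref{coercive} (coercivity) then yields
\begin{equation}\label{apriori}
\int_{\partial H}\varrho\,t\theta u_-^2\le C_0|\mu|^2,\qquad\|u\|_{H^1(B_R^+)}\le C_R|\mu| ,
\end{equation}
with constants independent of $t$ and $\theta$.

Since $\sigma^2\le(\max\theta)\,t\theta u_-^2$, all such $\sigma$ lie in a fixed ball of $L^2(\Omega)$. On a larger ball the Leray--Schauder degree of $I-t\mathcal K$ is therefore independent of $t$, and equals $1$. So $\mathcal K$ has a fixed point.

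\textbf{Passage to the limit.} Choose $\theta=\theta_j$ with $\theta_j\ge j$ on $\{|x|\le j\}$, and let $u_j$ be the resulting functions, with $t=1$. By \eqref{apriori} a subsequence converges weakly in $H^1_{\mathrm{loc}}(\overline H)$ and smoothly on compact subsets of $H$. The limit $u$ satisfies $\cE(u)=\mu$. The traces converge in $L^2_{\mathrm{loc}}$, so $u\ge0$ on $\partial H$ by the first bound in \eqref{apriori}.

For $v$ and $\eta$ as in Theorem \ref{regularity}(a),
\[
\int_H\nabla u_j\cdot\nabla\big(\eta(v-u_j)\big)=\int_{\partial H}\theta_j(u_j)_-\,\eta\,(v-u_j)\ge0 .
\]
This inequality passes to the limit because $\int\eta|\nabla u_j|^2$ is weakly lower semicontinuous. So $u$ is a global solution. By \eqref{penalized} and lower semicontinuity, $\cW(u(R\,\cdot))\le0$ for all $R\ge1$. Proposition \ref{criterion} (growth criterion) gives $u\in\cS_k$.
\end{proof}

For $k=2$ we need a second existence statement, in which the solutions are explicit. Let $1\le m\le n$, write $x=(x',x'')\in\R^m\times\R^{n-m}$, and fix
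\begin{equation}\label{defp}
p(X)=\sum_{i\le m}a_i(x_i^2-y^2),\qquad a_1,\dots,a_m>0 .
\end{equation}
For $b\in(0,\infty)^m$ put
\[
\omega(\tau)=\tau^{-1/2}\prod_{i\le m}(b_i+\tau)^{-1/2},\qquad a_i(b)=\int_0^\infty\frac{\omega(\tau)}{b_i+\tau}\,d\tau .
\]

\begin{proposition}[prescribed blowdown]\label{axes}
There is $b\in(0,\infty)^m$ with $a_i(b)=a_i$ for all $i$.
\end{proposition}

\begin{proof}
With $t_i=1/b_i$ we have $a_i(b)=(t_1\cdots t_m)^{1/2}\alpha_i(t)$, where
\[
\alpha_i(t)=\int_0^\infty\frac{t_i\,\tau^{-1/2}}{1+\tau t_i}\prod_{j\le m}(1+\tau t_j)^{-1/2}\,d\tau\le\pi t_i^{1/2}.
\]
The function $\alpha_i$ is continuous on the closed simplex $\{t_j\ge0,\ \sum t_j=1\}$ and vanishes exactly where $t_i=0$. So $\alpha/\sum_i\alpha_i$ maps the simplex to itself and preserves every face. The linear homotopy to the identity shows that it has degree one. Hence it maps the open simplex onto itself. Finally, $a_i(\lambda b)=\lambda^{-(m+1)/2}a_i(b)$ lets us adjust the common factor.
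\end{proof}

Fix such a $b$. Let $\xi\in\R^{n-m}$ and $c\in\R$, with $\xi\ne0$ or $c\ge0$. Define
\[
g_\tau=\sum_{i\le m}\frac{x_i^2}{b_i+\tau}+\frac{y^2}\tau,\qquad h_\tau=2\xi\cdot x''+c+|\xi|^2\tau,
\]
and
\begin{equation}\label{defv}
v_{\xi,c}=p-\int_0^\infty\min(g_\tau,h_\tau)\,\omega(\tau)\,d\tau .
\end{equation}

\begin{proposition}[quadric solutions]\label{explicit}
The function $v_{\xi,c}$ is a global solution with $v_{\xi,c}=p+O(|X|^{3/2})$ at infinity, and its contact set is
\[
K=\Big\{\sum_{i\le m}x_i^2/b_i\le2\xi\cdot x''+c\Big\}.
\]
\end{proposition}

\begin{proof}
Since $v_{0,0}=p$, we may assume $(\xi,c)\ne(0,0)$. We always have $|\min(g_\tau,h_\tau)|\le|h_\tau|$. For $\tau\ge C(1+|X|)$ we have $0\le\min(g_\tau,h_\tau)\le|X|^2/\tau$. As $\omega\le C\tau^{-1/2}$, the integral in \eqref{defv} converges locally uniformly in $\R^{n+1}$ and is $O(|X|^{3/2})$.

Let $Q_\tau=g_\tau-h_\tau$. One computes
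\[
|\nabla Q_\tau|^2=-4\partial_\tau Q_\tau,\qquad\omega\,\Delta Q_\tau=-4\omega' .
\]
Consider
\[
v^\varepsilon=\int_\varepsilon^\infty(Q_\tau)_+\,\omega\,d\tau-2\omega(\varepsilon)y^2 .
\]
We have $(Q_\tau)_+=g_\tau-\min(g_\tau,h_\tau)$ and $2\omega(\varepsilon)=\int_\varepsilon^\infty\big(\frac1\tau+\sum_i\frac1{b_i+\tau}\big)\omega\,d\tau$. Hence $v^\varepsilon\to v_{\xi,c}$ locally uniformly as $\varepsilon\to0$.

Where $Q_\varepsilon(X)>0$, the function $\tau\mapsto Q_\tau(X)$ has a unique zero $\lambda(X)>\varepsilon$. This zero is simple, and $\nabla\lambda\cdot\nabla Q_\tau=4$ at $\tau=\lambda$. On this set,
\[
\Delta v^\varepsilon=-4\int_\varepsilon^\lambda\omega'\,d\tau+4\omega(\lambda)-4\omega(\varepsilon)=0 .
\]
Where $Q_\varepsilon<0$ we have $\Delta v^\varepsilon=-4\omega(\varepsilon)$, and $v^\varepsilon$ is $C^1$ across the smooth hypersurface $\{Q_\varepsilon=0\}$. So $v^\varepsilon$ is superharmonic.

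The closed sets $\{Q_\varepsilon\le0\}$ decrease to $K\times\{0\}$ as $\varepsilon\downarrow0$. Thus $v_{\xi,c}$ is superharmonic, and harmonic outside $K\times\{0\}$. Its trace $\int_0^\infty(Q_\tau(x,0))_+\,\omega\,d\tau$ is nonnegative and vanishes exactly on $K$. Theorem \ref{regularity}(b) completes the proof.
\end{proof}

Let $\mathcal F_p$ consist of the translates, by vectors $z\in\R^m\times\{0\}$, of the functions $v_{\xi,c}$ and of the polynomials $p+t$ with $t\ge0$.

\begin{corollary}[quadric solutions with prescribed spectral value]\label{local}
Let $k=2$. Then $\cE(\mathcal F_p)$ contains a neighborhood of $\cE(p)$ in $\cP_1^*$.
\end{corollary}

\begin{proof}
We parametrize $\mathcal F_p$ by $(z,\xi,t)\in\R^m\times\R^{n-m}\times\R$ as $V_{\xi,t}(\cdot-z)$, where $V_{\xi,t}$ is defined as follows.
\begin{itemize}
\item If $t\le0$, let $V_{\xi,t}=v_{\xi,c}$ with $c=-t$.
\item If $t>0$ and $\xi\ne0$, let $V_{\xi,t}=v_{\xi,c}$, where $c<0$ is the unique number with $\int_0^\infty(c+|\xi|^2\tau)_-\,\omega\,d\tau=t$.
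\item If $t>0$ and $\xi=0$, let $V_{0,t}=p+t$.
\end{itemize}
This parametrization is injective. Indeed, a contact set with nonempty interior determines $(z,\xi,c)$, and the remaining members are the distinct polynomials $p(\cdot-z)+t$.

We check continuity with respect to locally uniform convergence. It is clear on $\{\xi\ne0\}$, and also for the restriction to $\{\xi=0\}$. Now let $0\ne\xi\to0$ with $t$ and $X$ bounded. Then $c$ is bounded, because $t\ge(|c|-1)\int_0^1\omega$ when $t>0$ and $|\xi|\le1$.

Replace $h_\tau$ by $h^0_\tau=c+|\xi|^2\tau$ in \eqref{defv}. This changes the minimum by at most $C|\xi|$, and only for $\tau\le C|\xi|^{-2}$. Since $\omega\le C\min(\tau^{-1/2},\tau^{-1})$, the resulting error is $O(|\xi|\log(1/|\xi|))$.

Next, $\min(g_\tau,h_\tau^0)$ differs by at most $\min(|X|^2/\tau,|\xi|^2\tau)$ from $\min(g_\tau,c)$ if $t\le0$, and from $-(h^0_\tau)_-$ if $t>0$. The integral of this error against $\omega$ tends to zero. So $V_{\xi,t}-V_{0,t}\to0$, which proves continuity.

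By Theorem \ref{uniqueness} (spectral uniqueness), $\cE$ is injective on $\mathcal F_p$. We obtain a continuous injection from $\R^{n+1}$ into the $(n+1)$-dimensional space $\cP_1^*$, sending $0$ to $\cE(p)$. Its image is open by invariance of domain.
\end{proof}

\section{Classification and moduli space}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{uniqueness} (spectral uniqueness) gives injectivity and the upper bound. Theorem \ref{existence} (existence with prescribed spectral value) gives surjectivity. The lower bound is the interior estimate at $e$ for the harmonic function $u-v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quadrics}]
Take $k=2$ and write $u_R=R^{-2}u(R\,\cdot)$. By Proposition \ref{integer} (integer blowdowns), there are $R_i\to\infty$ such that $u_{R_i}$ converges to an even, $2$-homogeneous harmonic polynomial $p$, which is nonnegative on $\partial H$.

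Suppose first that $p=0$. Proposition \ref{identity} gives $\cW(u(R\,\cdot))=0$ for all $R$, so $\kappa(u)<2$ by Proposition \ref{criterion} (growth criterion). If $K(u)$ is empty or all of $\R^n$, reflection and Liouville's theorem give (i) or (ii). Otherwise, translate so that $0\in\partial K(u)$. Theorem \ref{frequency} then gives $\kappa(u)=3/2$ and $N\equiv3/2$, and (iii) follows.

Now suppose $p\ne0$. After a rotation, $p$ has the form \eqref{defp}. Since $\cE(u_{R_i})\to\cE(p)$, Corollary \ref{local} provides, for each large $i$, some $v\in\mathcal F_p$ with $\cE(v)=\cE(u_{R_i})$. The quadratic rescalings of $u_{R_i}-v$ by the factors $R_j/R_i$ tend to zero as $j\to\infty$. By Theorem \ref{uniqueness} (spectral uniqueness), $u_{R_i}=v$. Proposition \ref{explicit} (quadric solutions) gives (i) or (iv). It also shows that $u_R\to p$ along every sequence, so $u_R\in\mathcal F_p$ for all large $R$.

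Every set in (iv) occurs, because Proposition \ref{explicit} applies to any $b$, with $a_i=a_i(b)$. Finally, such a set determines its defining quadratic polynomial up to a positive factor. It therefore determines the quadratic form $\sum x_i^2/b_i$, and hence $p$, up to a positive factor. So two solutions with this contact set have the same $p$ after one of them is multiplied by a constant. For large $R$ their rescalings are members of $\mathcal F_p$ with the same contact set, and thus coincide.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cones}]
The form $J$ is $O(n)$-invariant, so $\cE_k$ is equivariant. By Theorem \ref{main}, the set $\cS_k^G$ of $G$-invariant elements of $\cS_k$ is homeomorphic to the space of $G$-invariant elements of $\cP_{k-1}^*$. This is a Euclidean space of dimension $\dim\cP_{k-1}^G$.

By assumption $\dim\cP_j^G>\dim\cP_{j-1}^G$. Euclidean spaces of different dimensions are not homeomorphic, so the inclusion $\cS_j^G\subset\cS_{j+1}^G$ is strict. As $j$ is odd, any $u$ in the difference has $j<\kappa(u)<j+1$. Each blowdown of $u$ is a solution of the required kind.

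For the last assertion, let $G$ be generated by the rotation by $2\pi/j$, which fixes $\operatorname{Re}(x_1+ix_2)^j$.
\end{proof}

\end{document}
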